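\documentclass[12pt,leqno,oneside]{amsart}
\usepackage{mathrsfs}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[width=6.4in,height=8.5in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\db}{\overline\partial}
\newcommand{\wi}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{On the $\cC^1$ convergence of Bergman geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every polarized manifold of dimension at least four carries Bergman geodesic segments and rays, with smooth data, which do not converge in the $\cC^1$ topology. This disproves the folklore conjecture on the $\cC^1$ convergence of quantized geodesics. The same failure occurs for the potentials of partial Bergman kernels. Finally, we prove that on compact Riemann surfaces the Bergman geodesic segments do converge in $\cC^1$.
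\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

Bergman geodesics are finite dimensional approximations of geodesics in the space of K\"ahler potentials. They arise in the study of canonical metrics and of stability \cite{Do01,AT03,PS06,PS07}. We work in the following setting.

\medskip

(A) $X$ is a projective manifold of dimension $n$ with a K\"ahler form $\omega$, $L$ is an ample line bundle, $\Sigma\neq\emptyset$ is a smooth hypersurface of $X$, and $\kappa>0$.

\smallskip

(B) $h_0$ and $h_1$ are smooth Hermitian metrics on $L$ with positive curvature.

\medskip

\noindent
For $j=0,1$ and a section $S$ of $L^p$ we set
\[
\|S\|_j^2=\int_X|S|^2_{h_j^p}\,\frac{c_1(L,h_j)^n}{n!}\,\cdot
\]
To a $\|\cdot\|_0$-orthonormal basis $\{S_i\}$ of $H^0(X,L^p)$ and real numbers $w_i$ we associate
\begin{equation}\label{e:geod}
F_{p,t}=\sum_i e^{2tw_i}|S_i|^2_{h_0^p}\,,\qquad \phi_{p,t}=\frac1{2p}\log F_{p,t}\,.
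\end{equation}
The \emph{Bergman geodesic segment} from $h_0$ to $h_1$ is obtained by taking the basis orthogonal for $\|\cdot\|_1$ as well, with $\|S_i\|_1=e^{-w_i}$ and $0\leq t\leq1$. The \emph{Bergman geodesic ray} from $h_0$ defined by $(\Sigma,\kappa)$ is obtained by taking a basis which contains a basis of each subspace $H^0(X,L^p\otimes\cO(-m\Sigma))$, with $w_i=\min\{\ord_\Sigma S_i,\lfloor\kappa p\rfloor\}$ and $t\geq0$. For small rational $\kappa$ this is, up to normalization, the ray of the ample test configuration given by the deformation to the normal cone of $\Sigma$ \cite{PS07,RWN14}.

Phong and Sturm \cite{PS06,PS07} proved that $\phi_{p,t}$ converges in a weak sense to a geodesic segment, respectively ray, $\phi_t$. For segments, Berndtsson \cite{B09,B18} showed that the convergence is uniform. The limits are of class $\cC^{1,\alpha}$ \cite{Ch00,PS10}, and in fact $\cC^{1,1}$ \cite{CTW17,CTW18}, so it is natural to expect that the first derivatives converge too. For torus invariant data on a toric manifold, Song and Zelditch proved $\cC^2$ convergence for segments \cite{SZ10} and $\cC^1$ convergence for rays \cite{SZ12}. Without symmetry the question has remained open. Finski \cite{Fi24} records the $\cC^1$ convergence of quantized rays as a folklore conjecture, and supports it by his asymptotics for weighted Bergman kernels. See also \cite{BD26} for recent second order estimates in K\"ahler quantization.

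Our main result is that the conjecture is false, for rays as well as for segments. Below, $B(x,r)$ is the ball for the distance induced by $\omega$, and the oscillation of a $1$-form is computed in a fixed chart.

\begin{Theorem}\label{T:mt1}
Let $X,L,\Sigma,\kappa$ be as in (A), with $n\geq4$. There exist metrics $h_0,h_1$ as in (B), a point $x_0\in X\setminus\Sigma$ and a constant $C>1$ with the following property. Let $\phi_p=\phi_{p,1/2}$, where $\phi_{p,t}$ is either the Bergman geodesic segment or the Bergman geodesic ray. Then for all large $p$,
\begin{equation}\label{e:main}
\osc_{B(x_0,C/p)}d\phi_p\geq\frac1C\,,\qquad
\sup_{B(x_0,C/p)}|dd^c\phi_p|_\omega\geq\frac pC\,\cdot
\end{equation}
In particular, no subsequence of $\{\phi_p\}$ converges in $\cC^1$ on a neighborhood of $x_0$.
\end{Theorem}

The metrics $h_0,h_1$ can be taken equal to any given positive metric outside a small ball. The theorem applies to $\mathbb P^4$, so torus invariance cannot be dropped in \cite{SZ10,SZ12}. On projective space the failure occurs exactly at the level $\cC^1$, because the segments are uniformly Lipschitz there (Remark \ref{R:lip}).

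The ray is a superposition of the \emph{partial Bergman kernel functions}
\begin{equation}\label{e:P}
P_{p,m}(x)=\max\big\{|S(x)|^2_{h_0^p}:\,S\in H^0(X,L^p\otimes\cO(-m\Sigma)),\ \|S\|_0\leq1\big\}.
\end{equation}
For small $a>0$, the function $P_{p,\lfloor ap\rfloor}$ decays exponentially near $\Sigma$ \cite{Be07,RS17,CM17}. The rate of decay is given by an envelope which is $\cC^{1,1}$ on $X\setminus\Sigma$ \cite{Be07,McC18}. Here too the first derivatives need not converge.

\begin{Theorem}\label{T:mt2}
With $h_0$ and $x_0$ as in Theorem \ref{T:mt1}, there exists $a>0$ such that, for all large $p$, the function $\phi_p=\frac1{2p}\log P_{p,\lfloor ap\rfloor}$ is smooth on $X\setminus\Sigma$ and satisfies \eqref{e:main}.
\end{Theorem}

Some restriction on the dimension is necessary, at least for segments.

\begin{Theorem}\label{T:mt3}
Let $X$ be a compact Riemann surface and let $h_0,h_1$ be as in (B). For every $t\in(0,1)$, the Bergman geodesic segment $\phi_{p,t}$ converges to $\phi_t$ in $\cC^1(X)$.
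\end{Theorem}

We do not know what happens in dimensions two and three.

Our method comes from the work of Coman and Marinescu \cite{CM17}. They bound a partial Bergman kernel from above by dividing out the equation of $\Sigma$ and using the sub-average inequality. They bound it from below by viewing the sections that vanish along $\Sigma$ as the $L^2$ sections for a metric with a logarithmic pole. For that metric they construct peak sections on a $p$-dependent scale, following Tian and Berndtsson \cite{Ti90,B03}. We carry out both steps deep inside the region of exponential decay, with a singular metric whose curvature vanishes along a cone of complex lines. Our sections peak along the whole cone.

The new ingredient is the choice of the weight. On the cone it is the real part of a function $H$ which is holomorphic on each line, but is not the restriction of a holomorphic function near the vertex $x_0$. This forces sections to be smaller at $x_0$, by a factor $1/p$, than one would expect. Their derivatives suffer no such loss. Hence the kernel has a dip of width $1/p$ at $x_0$, which gives \eqref{e:main}. The idea of studying a Monge--Amp\`ere solution through the discs on which it is harmonic is classical; see for example \cite{LV13,RWN15}.

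\section{Preliminaries}\label{S:prelim}

The weight $\varphi$ of a metric $h$ in a local frame $e_L$ is defined by $|e_L|_h=e^{-\varphi}$. Thus $c_1(L,h)=dd^c\varphi$, where $dd^c=\frac i\pi\partial\db$. We write psh for plurisubharmonic. The letters $C,c$ denote positive constants independent of $p$ and $m$, and $p$ is always assumed large. We fix a smooth function $\theta:[0,\infty)\to[0,1]$ with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty)$.

\subsection{Bergman kernel functions}
For segments, the role of $P_{p,m}$ is played by
\begin{equation}\label{e:R}
R_{p,m}(x)=\max\big\{|S(x)|^2_{h_0^p}:\,S\in H^0(X,L^p),\ \|S\|_{(m)}\leq1\big\},
\end{equation}
where $m\in\R$ and $\|S\|_{(m)}^2:=\|S\|_0^2+e^{2m}\|S\|_1^2$. Part (i) of the next lemma is the classical description of the interpolation of two Hilbert norms.

\begin{Lemma}\label{L:dec}
(i) For the segment and $0<t<1$ we have
\begin{equation}\label{e:int}
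F_{p,t}=\frac{2\sin\pi t}{\pi}\int_\R e^{2tm}R_{p,m}\,dm\,,\qquad
\frac14\,F_{p,1/2}\leq\sum_{m\in\Z}e^mR_{p,m}\leq4F_{p,1/2}\,.
\end{equation}

(ii) For the ray we have $F_{p,1/2}\leq\sum_{m=0}^{\lfloor\kappa p\rfloor}e^mP_{p,m}\leq2F_{p,1/2}$.
\end{Lemma}

\begin{proof}
For the segment, the basis $\{S_i\}$ is orthogonal for $\|\cdot\|_{(m)}$, so
\begin{equation}\label{e:Rsum}
R_{p,m}=\sum_i\frac{|S_i|^2_{h_0^p}}{1+e^{2(m-w_i)}}\,\cdot
\end{equation}
Now use that $\int_\R e^{2tm}(1+e^{2m})^{-1}dm=\pi/(2\sin\pi t)$, and that $\sum_{m\in\Z}(2\cosh(m-w))^{-1}$ lies in $[1/4,4]$ for all $w\in\R$. For the ray, $P_{p,m}=\sum_{w_i\geq m}|S_i|^2_{h_0^p}$ when $0\leq m\leq\lfloor\kappa p\rfloor$, and $e^w\leq\sum_{m=0}^we^m\leq2e^w$ for integers $w\geq0$.
\end{proof}

\subsection{Geometric set-up}\label{ss:geo}
From here to the end of Section \ref{S:geod} we assume $n\geq4$. We begin with a model on $\C^4$. For $Z=(\lambda,z)\in\C\times\C^3$ and a small constant $\delta>0$, put
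\begin{gather*}
y=(z_1^8-\lambda^8,\ z_2^8-\lambda^8,\ z_3^8-\lambda^8),\\
Q(z)=z_3^7\Big(z_1^7z_2^7+z_1^9z_2^5-\frac12\,z_1^5z_2^9\Big),\qquad
H(Z)=\delta\,\frac{Q(z)}{\lambda}\,\cdot
\end{gather*}
The cone $\Gamma=\{y=0\}$ is the union of the $512$ lines $z=\lambda\sigma$, where $\sigma$ runs over
\[
\mathcal G=\{\sigma\in\C^3:\,\sigma_1^8=\sigma_2^8=\sigma_3^8=1\}.
\]
The function $H$ is homogeneous of degree $20$, and $H(\lambda,\lambda\sigma)=\delta Q(\sigma)\lambda^{20}$. Define
\[
\Psi(Z)=|y|^2+|y|^2|Z|^4+\theta\Big(\frac{|y|}{2|\lambda|^8}\Big)\re H(Z),
\]
where the last term is taken to be $0$ if $\lambda=0$.

\begin{Lemma}\label{L:model}
If $\delta$ is small, then $\Psi$ is a psh function of class $\cC^2$ on $\C^4$, and:

(i) $-C|Z|^{20}\leq\Psi-|y|^2\leq C|Z|^{20}$ on $\C^4$.

(ii) $\Psi=\re H+|y|^2(1+|Z|^4)$ where $|y|\leq2|\lambda|^8$ and $\lambda\neq0$.

(iii) There is a smooth function $\Psi'\geq\Psi$, equal to $\Psi$ for $|Z|\geq1/10$, such that $\Psi'+\frac12|\lambda|^2$ is strictly psh on $\C^4$.
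\end{Lemma}

\begin{proof}
If $\lambda=0$ and $Z\neq0$ then $y\neq0$, so the last term of $\Psi$ vanishes near such points. Hence $\Psi-|y|^2$ is smooth on $\C^4\setminus\{0\}$ and positively homogeneous of degree $20$. It is therefore of class $\cC^2$ and satisfies (i). Assertion (ii) is clear.

The psh function $|y|^2|Z|^4$ is strictly psh where $y\neq0$. Indeed, write it as $e^g$, with $g=\log|y|^2+2\log|Z|^2$. A null vector of its Levi form is null for that of $\log|Z|^2$, so it is a multiple of the Euler vector. It is also annihilated by $\partial g$, which takes the value $10$ on the Euler vector. So it is zero.

The last term of $\Psi$ is pluriharmonic outside the cone $\{2|\lambda|^8\leq|y|\leq4|\lambda|^8\}$. This cone meets the unit sphere in a compact subset of $\{y\neq0\}$. By homogeneity, for small $\delta$ the function $\Psi-|y|^2$ is psh on $\C^4$, and strictly psh where $y\neq0$.

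At points of $\Gamma\setminus\{0\}$ the functions $(\lambda,y)$ are local coordinates. Hence $\Psi+\frac12|\lambda|^2$ is strictly psh on $\C^4\setminus\{0\}$. Let $\Psi_1=\Psi+\delta'\theta(20|Z|)|Z|^2$. For small $\delta'>0$, the function $\Psi_1+\frac12|\lambda|^2$ is strictly psh everywhere. Take a smooth $\Psi_2\geq\Psi_1$ on the unit ball, sufficiently $\cC^2$-close to $\Psi_1$, and put $\Psi'=\Psi_1+\theta(20|Z|)(\Psi_2-\Psi_1)$.
\end{proof}

We now transplant the model to $X$. Let $h$ be a smooth positive metric on $L$. Choose coordinates $\xi=(\zeta,z,v)\in\C\times\C^3\times\C^{n-4}$, centered at a point of $\Sigma$, in which $\Sigma=\{\zeta=0\}$. Choose a frame $e_L$ in which the weight $\varphi$ of $h$ satisfies $c|\xi|^2\leq\varphi\leq C|\xi|^2$ near the center. Write $\B_r=\{|\xi|<r\}$. We dilate the coordinates and multiply $e_L$ by a constant so that, for some $R>12$ and $\varepsilon>0$, both are defined near $\overline\B_R$ and
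\[
\varphi\leq-\varepsilon\ \text{ on }\B_{12}\,,\qquad\varphi\geq2\varepsilon\ \text{ near }\partial\B_R\,.
\]
Let $S_\Sigma$ be a canonical section of $\cO(\Sigma)$. Choose a smooth metric $h_\Sigma$ on $\cO(\Sigma)$ such that the function $\varrho:=\log|S_\Sigma|_{h_\Sigma}$ equals $\log|\zeta|$ near $\overline\B_R$. Set
\[
\zeta_0=e^{-1/2},\qquad\lambda=\zeta-\zeta_0,\qquad Z=(\lambda,z),\qquad x_0=(\zeta_0,0,0).
\]
Fix a smooth radial subharmonic function $\tau(\zeta)$ which vanishes for $|\zeta|\leq2$ and is positive for $|\zeta|>2$. For $j=0,1$ put
\[
\psi=\Psi(Z)+\tau(\zeta)+|v|^2,\qquad
\psi_j=\Psi'(Z)+\tau(\zeta)+|v|^2+\tfrac12\big(e^{2j}|\zeta|^2-1\big).
\]
Then $\psi$ is psh, and $\psi_0,\psi_1$ are smooth and strictly psh. Choose $l_0\geq1$ such that $L^{l_0}\otimes\cO(-\Sigma)$ is globally generated. We fix $a>0$ so small that
\begin{equation}\label{e:a}
\begin{gathered}
2a\leq\min\{\kappa,1/l_0\},\qquad c_1(L,h)\geq2a\,c_1(\cO(\Sigma),h_\Sigma),\\
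2a\big(1+\max_X\varrho\big)\leq\varepsilon,\qquad
a\big(|\psi|+|\psi_0|+|\psi_1|\big)\leq\varepsilon/4\ \text{ on }\overline\B_R\,,
\end{gathered}
\end{equation}
and we write throughout
\[
q=ap\,.
\]

Let $\wi\max$ be a regularized maximum which dominates $\max$ and agrees with it when the arguments differ by at least $\varepsilon/2$. We define $h_j$ to be $h$ outside $\B_R$, and to have the weight $\varphi_j=\wi\max\{\varphi,a\psi_j\}$ on $\B_R$. These are smooth positive metrics, and they are the ones of Theorem \ref{T:mt1}.

We also define a continuous metric $h_*$. It equals $he^{2\varepsilon}$ outside $\B_R$, and has the weight $\varphi_*=\max\{\varphi-\varepsilon,a\psi\}$ on $\B_R$. By \eqref{e:a},
\begin{equation}\label{e:local}
\varphi_j=a\psi_j\,,\quad\varphi_*=a\psi\quad\text{on }\B_{12}\,.
\end{equation}
Moreover,
\begin{equation}\label{e:pos}
c_1\big(L,h_*e^{-2b\varrho}\big)\geq0\quad\text{on $X$, for }0\leq b\leq2a .
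\end{equation}
Indeed, on $\B_R$ both $\varphi_*$ and $\varrho$ are psh, and near $X\setminus\B_R$ we use the second condition in \eqref{e:a}.

The singular metrics on $L^p$ that we need are
\[
\wi h_{p,m}=h_*^p\,e^{-2m\varrho}.
\]
As in \cite{CM17}, a holomorphic section which is $L^2$ for $\wi h_{p,m}$ vanishes to order at least $m$ along $\Sigma$. To compare $\wi h_{p,m}$ with $h_j^p$ we set
\[
\ell_j=j+\log|\zeta|\,,\qquad
\gamma(\ell)=m\ell-\frac q2\big(e^{2\ell}-1\big)=(m-q)\ell-\frac q2\big(e^{2\ell}-1-2\ell\big).
\]

\begin{Lemma}\label{L:comp}
If $|m-q|\leq\sqrt p$, then
\[
\gamma(\ell)\leq C-cp\min\{\ell^2,1\}\ \text{ for }\ell\in\R,\qquad
e^{2jm}h_j^p\leq C\,\wi h_{p,m}\ \text{ on $X$, for }j=0,1 .
\]
\end{Lemma}

\begin{proof}
Since $e^{2\ell}-1-2\ell\geq\min\{\ell^2,|\ell|\}$, we have $\gamma(\ell)\leq\sqrt p\,|\ell|-\frac{ap}2\min\{\ell^2,|\ell|\}$. This gives the first inequality.

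The second one says that $p\varphi_*+m\varrho+jm\leq p\varphi_j+C$. As $0\leq m\leq2q$, \eqref{e:a} gives
\[
p(\varphi-\varepsilon)+m\varrho+jm\leq p\varphi\leq p\varphi_j\quad\text{on }X.
\]
On $\B_R$ we also have $q\psi+m\varrho+jm\leq q\psi_j+\gamma(\ell_j)\leq p\varphi_j+C$.
\end{proof}

On $\B_R$ we write sections as $S=s\,e_L^{\otimes p}$. If $K$ is one of $P_{p,m}$, $R_{p,m}$, $F_{p,t}$, we let $\wh K=Ke^{2p\varphi_0}$. Thus $\wh K$ is defined like $K$, with $|s|^2$ in place of $|S|^2_{h_0^p}$.

\section{Upper estimate at the vertex}\label{S:upper}

We prove here the following bound. The sub-average inequality alone would give the exponent $n-1/2$.

\begin{Theorem}\label{T:upper}
For all $m\in\Z$ we have
\[
e^m\wh R_{p,m}(x_0)\leq Cp^{n-5/2}\,e^{-2|m-q|/\sqrt p}.
\]
The same estimate holds for $e^m\wh P_{p,m}(x_0)$ when $m\geq0$.
\end{Theorem}

The extra factor $p^{-2}$ comes from the next lemma, which rests on an instance of the Euler--Jacobi vanishing formula.

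\begin{Lemma}\label{L:res}
Let $f$ be holomorphic near $0\in\C^4$. For $\sigma\in\mathcal G$ put
\[
g_\sigma(\lambda)=f(\lambda,\lambda\sigma)\exp\big(-q\delta Q(\sigma)\lambda^{20}\big).
\]
Then
\[
512\,q\delta\,f(0)=-\frac1{20!}\sum_{\sigma\in\mathcal G}\sigma_1\sigma_2\sigma_3\,g_\sigma^{(20)}(0).
\]
\end{Lemma}

\begin{proof}
The sum $\sum_\sigma\sigma_1\sigma_2\sigma_3\,\sigma^\alpha$ equals $512$ if $\alpha_1\equiv\alpha_2\equiv\alpha_3\equiv7$ modulo $8$, and is zero otherwise. Therefore
\[
\sum_\sigma\sigma_1\sigma_2\sigma_3\,f(\lambda,\lambda\sigma)=O(\lambda^{21}),\qquad
\sum_\sigma\sigma_1\sigma_2\sigma_3\,Q(\sigma)=512 .
\]
Since $g_\sigma(0)=f(0)$, the coefficient of $\lambda^{20}$ in $f(\lambda,\lambda\sigma)$ is $g_\sigma^{(20)}(0)/20!+q\delta Q(\sigma)f(0)$. Multiply by $\sigma_1\sigma_2\sigma_3$ and sum over $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:upper}]
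Let $S\in H^0(X,L^p)$. We apply Lemma \ref{L:res} to $f(Z)=\zeta^{-m}s(\zeta,z,0)$, and regard $g_\sigma$ as a function of $\zeta=\zeta_0+\lambda$. It is holomorphic for $0<|\zeta|<2$. If $S$ vanishes to order at least $m$ along $\Sigma$, it is holomorphic for $|\zeta|<2$.

For $j=0,1$, let $\mathcal A_j$ be the ring in the $\zeta$-plane given by
\[
p^{-1/2}\leq\pm\,\ell_j\leq2p^{-1/2},
\]
where the sign is $+$ if $m\geq q$ and $-$ otherwise. On $\mathcal A_j$ we have $|\lambda|\geq1/6$. Fix $\zeta\in\mathcal A_j$, and let $D_\zeta$ be the ball of radius $p^{-1/2}$ about $(\lambda\sigma,0)$ in the variables $(z,v)$. There $|y|\leq Cp^{-1/2}$. By \eqref{e:local} and Lemma \ref{L:model},
\[
p\varphi_j=q\re H+\frac q2\big(e^{2\ell_j}-1\big)+O(1)\quad\text{on }D_\zeta\,.
\]
The sub-average inequality for the holomorphic function $se^{-qH}$ on $D_\zeta$ gives
\[
|g_\sigma(\zeta)|^2\,|\zeta|^{2m}e^{-q(e^{2\ell_j}-1)}\leq Cp^{n-1}\int_{D_\zeta}|s|^2e^{-2p\varphi_j},
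\]
with respect to Lebesgue measure. By the choice of sign, and since $q\ell_j^2\leq4a$,
\[
|\zeta|^{2m}e^{-q(e^{2\ell_j}-1)}=e^{-2jm}e^{2\gamma(\ell_j)}\geq c\,e^{-2jm}e^{2|m-q|/\sqrt p}.
\]
We integrate over $\mathcal A_j$, whose width is at least $cp^{-1/2}$. This yields a circle $T_j\subset\mathcal A_j$, centered at $0$, with
\begin{equation}\label{e:circle}
\int_{T_j}|g_\sigma|^2\,|d\zeta|\leq Cp^{n-1/2}\,e^{-2|m-q|/\sqrt p}\,e^{2jm}\|S\|_j^2\,.
\end{equation}

The point $\zeta_0$ lies between $T_1$ and $T_0$, at distance at least $1/6$ from both. Cauchy's formula and \eqref{e:circle} give
\[
|g_\sigma^{(20)}(\zeta_0)|^2\leq Cp^{n-1/2}\,e^{-2|m-q|/\sqrt p}\,\|S\|_{(m)}^2\,.
\]
If $S$ vanishes to order at least $m$ along $\Sigma$, only $T_0$ is needed, and we may replace $\|S\|_{(m)}$ by $\|S\|_0$. Since $|f(0)|^2=e^m|s(x_0)|^2$, the theorem follows from Lemma \ref{L:res}, \eqref{e:P} and \eqref{e:R}.
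\end{proof}

\section{Peak sections for the singular metric}\label{S:lower}

For $\mu>0$ let $\Delta_{p,\mu}$ be the disc $\{|\lambda|\leq\mu/p,\ z=0,\ v=0\}$, which is centered at $x_0$. The goal of this section is the following construction.

\begin{Theorem}\label{T:lower}
There is a constant $C$ with the following property. For every $\mu>0$, every $p\geq p(\mu)$ and every integer $m$ with $|m-q|\leq\sqrt p$, there exists $S\in H^0(X,L^p\otimes\cO(-m\Sigma))$ such that
\[
\|S\|_{(m)}^2\leq Cp^{1/2-n},\qquad|s|\geq\frac{\mu}{2p}\,|\zeta|^m\ \text{ on }\partial\Delta_{p,\mu}\,.
\]
\end{Theorem}

We will use Demailly's $L^2$ estimate \cite[Th\'eor\`eme 5.1]{De82} in the following form.

\begin{Theorem}\label{T:db}
Let $(X,\omega)$ be a compact K\"ahler manifold, and give $K_X^{-1}$ the metric induced by $\omega$. Let $(E,g)$ be a singular Hermitian line bundle with $c_1(E,g)+c_1(K_X^{-1},\omega)\geq\omega$ as currents. For every $\db$-closed $E$-valued $(0,1)$-form $\alpha$ with $\int_X|\alpha|_g^2\,\omega^n<\infty$, there is a section $u$ with $\db u=\alpha$ and $\int_X|u|^2_g\,\omega^n\leq C\int_X|\alpha|_g^2\,\omega^n$. The constant $C$ does not depend on $(E,g)$ or $\alpha$.
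\end{Theorem}

We would like to take $s=\zeta^m\lambda e^{qH}$ near $\Gamma$, but this function is singular along $\{\lambda=0\}$. The next lemma removes the singularity, order by order in $q$. The corrections vanish on $\Gamma$ to a high enough order to be harmless.

\begin{Lemma}\label{L:formal}
There exist $A_k\in\C[\lambda,\lambda^{-1},z]$, $k\geq0$, homogeneous of degree $20k+1$, such that:

(i) $A_0=\lambda$, and $E_k:=\sum_{\nu=0}^kH^\nu A_{k-\nu}/\nu!$ is a polynomial for every $k$.

(ii) For $k\geq1$, $A_k$ is a linear combination of terms $\lambda^bz^\alpha y^\beta$ with $b\in\Z$ and $|\beta|\geq2k$.
\end{Lemma}

\begin{proof}
We have $z_\nu^8=y_\nu+\lambda^8$. So the homogeneous elements $\lambda^bz^\alpha y^\beta$, with $b\in\Z$, $0\leq\alpha_\nu\leq7$ and $\beta_\nu\geq0$, form a basis of $\C[\lambda,\lambda^{-1},z]$. Those with $b\geq0$ form a basis of $\C[\lambda,z]$. Let $\Pi$ be the projection which keeps the basis elements with $b<0$ and kills the others. Define $A_0=\lambda$ and
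\[
A_k=-\Pi\Big(\sum_{\nu=1}^k\frac{H^\nu A_{k-\nu}}{\nu!}\Big),\qquad k\geq1 .
\]
Then $A_k$ is homogeneous of degree $20k+1$, and (i) holds.

We check (ii). First, $A_1=-\Pi(\delta Q)=0$. Next, $A_2=-\frac12\delta^2\,\Pi(Q^2/\lambda)$. The coefficients of $Q$ were chosen so that the monomial $z_1^{14}z_2^{14}z_3^{14}$ cancels in
\[
Q^2=z_3^{14}\Big(z_1^{18}z_2^{10}+2z_1^{16}z_2^{12}-z_1^{12}z_2^{16}+\frac14\,z_1^{10}z_2^{18}\Big).
\]
Each remaining monomial has the form $z^\alpha\prod_\nu(y_\nu+\lambda^8)^{\beta_\nu}$, with $\alpha_\nu\leq7$ and $|\beta|=4$. It contributes only the term $\lambda^{-1}z^\alpha y^\beta$ to $\Pi(Q^2/\lambda)$. So (ii) holds for $k=2$.

Finally let $k\geq3$. A basis element occurring in $A_k$ has $b\leq-1$ and $|\alpha|\leq21$. Hence
\[
8|\beta|=20k+1-b-|\alpha|\geq20k-19>8(2k-1),
\]
and so $|\beta|\geq2k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lower}]
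Put $N=5n+20$ and $r_p=p^{-1/18}$. Then
\[
p\,r_p^{20}=p^{-1/9}\to0,\qquad p\,r_p^{16}=p^{1/9}\to\infty .
\]
Define
\[
f_{\rm in}=\sum_{k=0}^Nq^kE_k\,,\qquad f_{\rm out}=e^{qH}\sum_{k=0}^Nq^kA_k\,,\qquad
f=\chi_1f_{\rm in}+(1-\chi_1)f_{\rm out}\,,
\]
where $\chi_1=\theta(|\lambda|/r_p)$. Let $\chi_2=\theta(|y|/r_p^8)$. Let $0\leq\eta(\zeta,v)\leq1$ be a fixed cut-off function, equal to $1$ on $\{|\zeta|\leq3,\,|v|\leq1\}$ and supported in $\{|\zeta|<4,\,|v|<2\}$. Then
\[
G=\eta\,\chi_2\,\zeta^mf\,e_L^{\otimes p}
\]
is a smooth section of $L^p$. It is supported in the compact subset
\[
\mathcal T_p=\{|y|\leq2r_p^8,\ |\zeta|\leq4,\ |v|\leq2\}
\]
of $\B_{12}$.

We first bound $f$ on $\mathcal T_p$. Where $|\lambda|\geq r_p$ we have $|y|\leq2|\lambda|^8$, hence $|Z|\leq C|\lambda|$. There, by homogeneity and Lemma \ref{L:model}(ii),
\begin{equation}\label{e:hom}
|A_k|\leq C|\lambda|^{20k+1},\qquad|H|\leq C|\lambda|^{20},\qquad|e^{qH}|\,e^{-q\Psi}\leq e^{-q|y|^2}.
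\end{equation}
Where $|\lambda|\leq2r_p$ we have $|Z|\leq Cr_p$. There $|f_{\rm in}|\leq C$, and $e^{-q\Psi}\leq Ce^{-q|y|^2}$ by Lemma \ref{L:model}(i). It follows that
\begin{equation}\label{e:crude}
|f|\,e^{-q\psi}\leq Cp^Ne^{-q(|y|^2+\tau+|v|^2)}\quad\text{on }\mathcal T_p\,.
\end{equation}
On the part of $\mathcal T_p$ where $r_p\leq|\lambda|\leq2r_p$, the definition of $E_k$ and \eqref{e:hom} give
\begin{equation}\label{e:match}
|f_{\rm out}-f_{\rm in}|=\bigg|\sum_{k=0}^Nq^kA_k\sum_{\nu>N-k}\frac{(qH)^\nu}{\nu!}\bigg|\leq Cr_p\,p^{-(N+1)/9}.
\end{equation}

We now correct $G$ to a holomorphic section. We have
\[
\db G=\zeta^m\Big[f\,\db(\eta\chi_2)+\eta\chi_2\,(f_{\rm in}-f_{\rm out})\,\db\chi_1\Big]e_L^{\otimes p}.
\]
On $\mathcal T_p$ the metric $\wi h_{p,m}$ has the weight $q\psi+m\log|\zeta|$. On the support of $\db(\eta\chi_2)$ we have $q(|y|^2+\tau+|v|^2)\geq cp^{1/9}$, and $|\db(\eta\chi_2)|\leq Cr_p^{-8}$. By \eqref{e:crude}, the first term has pointwise norm $O(p^{-\infty})$. By \eqref{e:match}, the second term has pointwise norm $O(p^{-(N+1)/9})$. Since $2(N+1)/9\geq n+4$,
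\[
\int_X|\db G|^2_{\wi h_{p,m}}\,\omega^n\leq Cp^{-n-4}.
\]

Fix an integer $p_1$ with $p_1c_1(L,h)+c_1(K_X^{-1},\omega)\geq\omega$. As $0\leq m\leq2a(p-p_1)$, \eqref{e:pos} shows that Theorem \ref{T:db} applies to the metric $h_*^{p-p_1}\otimes h^{p_1}e^{-2m\varrho}$ on $L^p$. The ratio of this metric to $\wi h_{p,m}$ is bounded above and below independently of $p$ and $m$. We obtain $u$ with
\begin{equation}\label{e:u}
\db u=\db G,\qquad\int_X|u|^2_{\wi h_{p,m}}\,\omega^n\leq Cp^{-n-4}.
\end{equation}
The section $S=G-u$ is holomorphic and is $L^2$ for $\wi h_{p,m}$. Hence it vanishes to order at least $m$ along $\Sigma$.

Next we estimate the norm of $S$. By \eqref{e:u} and Lemma \ref{L:comp}, $\|u\|_{(m)}^2\leq Cp^{-n-4}$. For $G$, \eqref{e:local} and Lemma \ref{L:comp} give
\[
e^{2jm}|G|^2_{h_j^p}\leq|f|^2e^{-2q\psi}e^{2\gamma(\ell_j)}\leq C|f|^2e^{-2q\psi}e^{-cp\min\{\ell_j^2,1\}}\quad\text{on }\mathcal T_p\,.
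\]
By \eqref{e:crude}, the region $|\ell_j|\geq1/10$ contributes an exponentially small amount to $e^{2jm}\|G\|_j^2$. In the remaining region $|\lambda|\geq1/6$, so $f=f_{\rm out}$. There Lemma \ref{L:formal}(ii) gives $|A_k|\leq C|y|^{2k}$, and therefore
\[
|f|^2e^{-2q\psi}\leq C\big(1+q|y|^2\big)^{2N}e^{-2q(|y|^2+|v|^2)}\leq Ce^{-q(|y|^2+|v|^2)}.
\]
In this region, for fixed $\zeta$, the map $z\mapsto y$ is at most $512$-to-one and its Jacobian is bounded below. We integrate in $y\in\C^3$, in $v\in\C^{n-4}$ and in $\zeta$. The result is
\[
e^{2jm}\|G\|_j^2\leq Cp^{-3}\,p^{-(n-4)}\,p^{-1/2}=Cp^{1/2-n}.
\]
Hence $\|S\|_{(m)}^2\leq Cp^{1/2-n}$.

It remains to evaluate $S$ at a point $x\in\partial\Delta_{p,\mu}$. Let $p\geq p(\mu)$. On the coordinate ball of radius $p^{-1/2}$ about $x$ we have $\eta=\chi_1=\chi_2=1$ and $|q\psi|\leq C$. So $u$ is holomorphic on this ball. Write $u=\wi u\,e_L^{\otimes p}$. The sub-average inequality for $\zeta^{-m}\wi u$ and \eqref{e:u} give
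\[
|\zeta^{-m}\wi u(x)|^2\leq Cp^n\,p^{-n-4}=Cp^{-4}.
\]
Moreover $E_0=\lambda$, and $E_k$ is a homogeneous polynomial of degree $20k+1$. So $|f_{\rm in}(x)-\lambda|\leq p^{-2}$ for $p\geq p(\mu)$. We conclude that
\[
|\zeta^{-m}s(x)|\geq\frac\mu p-\frac C{p^2}\geq\frac\mu{2p}\,\cdot\qedhere
\]
\end{proof}

\section{Estimates for Bergman geodesics}\label{S:geod}

\begin{proof}[Proof of Theorems \ref{T:mt1} and \ref{T:mt2}]
We treat the three cases together. Let $K_p$ denote $\wh F_{p,1/2}$ for the segment, or $\wh F_{p,1/2}$ for the ray, or $p^{1/2}e^m\wh P_{p,m}$ with $m=\lfloor ap\rfloor$. In each case $\phi_p=\frac1{2p}\log K_p-\varphi_0$ near $x_0$, up to an additive constant.

The function $K_p$ is smooth and positive near $x_0$. In the first two cases this holds because $L^p$ is globally generated. In the third, \eqref{e:a} gives $p-l_0m\geq p/2$, so
\[
L^p\otimes\cO(-m\Sigma)=\big(L^{l_0}\otimes\cO(-\Sigma)\big)^m\otimes L^{p-l_0m}
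\]
is globally generated, and $P_{p,m}>0$ on $X\setminus\Sigma$.

We have $\sum_{m\in\Z}e^{-2|m-q|/\sqrt p}\leq C\sqrt p$. So Lemma \ref{L:dec} and Theorem \ref{T:upper} give, in all three cases,
\begin{equation}\label{e:up}
K_p(x_0)\leq C_1\,p^{n-2}.
\end{equation}

Now let $\mu>0$, $p\geq p(\mu)$ and $|m-q|\leq\sqrt p$. By \eqref{e:a} we have $0\leq m\leq\lfloor\kappa p\rfloor$. The section given by Theorem \ref{T:lower} can be used in both \eqref{e:P} and \eqref{e:R}. It shows that
\[
\min\big\{e^m\wh P_{p,m},\,e^m\wh R_{p,m}\big\}\geq c\,\mu^2\,|\zeta/\zeta_0|^{2m}\,p^{n-5/2}\quad\text{on }\partial\Delta_{p,\mu}\,,
\]
with $c$ independent of $\mu$. On this circle $|\zeta/\zeta_0|^{2(m-q)}\to1$ as $p\to\infty$, uniformly in $m$. There are at least $\sqrt p$ admissible values of $m$. After increasing $C_1$, independently of $\mu$, Lemma \ref{L:dec} gives in all three cases
\begin{equation}\label{e:low}
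K_p\geq C_1^{-1}\mu^2\,|\zeta/\zeta_0|^{2q}\,p^{n-2}\quad\text{on $\partial\Delta_{p,\mu}$, for }p\geq p(\mu).
\end{equation}

Fix $\mu=eC_1$. On $\Delta_{p,\mu}$ consider the function of $\lambda$ given by
\[
\Phi_p=\frac1{2p}\log K_p-a\log|\zeta| .
\]
By \eqref{e:up} and \eqref{e:low},
\begin{equation}\label{e:dip}
\Phi_p(\lambda)\geq\Phi_p(0)+\frac1p\quad\text{for }|\lambda|=\frac\mu p\,\cdot
\end{equation}
Thus $\Phi_p$ has an interior minimum, where $d\Phi_p=0$. By the mean value theorem along a radius, there is also a point of the disc where $|d\Phi_p|\geq1/\mu$.

Again by \eqref{e:dip}, the function $\Phi_p-p|\lambda|^2/\mu^2$ attains its minimum at an interior point of the disc. At that point $\partial^2\Phi_p/\partial\lambda\partial\overline\lambda\geq p/\mu^2$.

On $\Delta_{p,\mu}$, the difference $\phi_p-\Phi_p$ equals $a\log|\zeta|-\varphi_0$ up to a constant. This function is smooth near $x_0$ and does not depend on $p$. Both inequalities in \eqref{e:main} follow.

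Finally, a sequence converging in $\cC^1$ near $x_0$ has equicontinuous differentials at $x_0$. The first inequality in \eqref{e:main} excludes this for every subsequence.
\end{proof}

\begin{Remark}\label{R:lip}
Let $(X,L)=(\mathbb P^n,\cO(1))$, with arbitrary $h_0,h_1$ as in (B). Every $U$ in the unitary group satisfies $\|U^*S\|_{(m)}\leq e^{Cp\dist(U,I)}\|S\|_{(m)}$. Hence the functions $\frac1{2p}\log R_{p,m}$ are Lipschitz, uniformly in $p$ and $m$. By \eqref{e:int}, so are the segments $\phi_{p,t}$. As they converge uniformly, they converge in $\cC^\alpha$ for all $\alpha<1$. Theorem \ref{T:mt1} is therefore sharp on the H\"older scale.
\end{Remark}

\section{Bergman geodesics on Riemann surfaces}\label{S:curves}

In this section $n=1$ and $h_0,h_1$ are arbitrary metrics as in (B). We prove Theorem \ref{T:mt3}. The main point is that the dip found above cannot occur on a curve.

\begin{Lemma}\label{L:lap}
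For all $m\in\R$ we have $|dd^c\log R_{p,m}|_\omega\leq Cp$ on $X$.
\end{Lemma}

\begin{proof}
Define a metric on $L^p$ by $g=h_0^p/R_{p,m}$. It has semipositive curvature, which gives the lower bound for $dd^c\log R_{p,m}$. Holomorphic sections satisfy $|S|_g\leq\|S\|_{(m)}$, and at each point equality holds for some $S\neq0$. The sub-average inequality gives $|S|^2_{h_j^p}\leq Cp\|S\|_j^2$. Hence
\begin{equation}\label{e:g}
h_0^p+e^{2m}h_1^p\leq Cp\,g\,.
\end{equation}
The ratio $\|S\|_1/\|S\|_0$ lies in $[e^{-Cp},e^{Cp}]$, and the Bergman kernel function of $\|\cdot\|_0$ lies in $[1,Cp]$ by \cite{Ti90}. Therefore
\begin{equation}\label{e:Rb}
e^{-Cp}\leq(1+e^{2m})R_{p,m}\leq e^{Cp}.
\end{equation}

Fix $x\in X$, a frame of $L$ near $x$, and a coordinate $z$ centered at $x$ and defined for $|z|<3$. We take them from a finite atlas, up to translation, so that all constants are independent of $x$. We use the standard formula
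\begin{equation}\label{e:metric}
\frac{\partial^2\log\wh R_{p,m}}{\partial z\partial\overline z}(x)=\frac{\max\{|s'(x)|^2:\,s(x)=0,\ \|S\|_{(m)}=1\}}{\wh R_{p,m}(x)}\,\cdot
\end{equation}
Let $S$ be admissible in \eqref{e:metric}, and put $G=\theta(|z|)S/z$. On $\{|z|\leq2p^{-1/2}\}$ each weight $p\varphi_j$ is harmonic up to a bounded error. The maximum principle and the sub-average inequality then give
\[
\int_{|z|\leq p^{-1/2}}|s/z|^2e^{-2p\varphi_j}\leq Cp\int_{|z|\leq2p^{-1/2}}|s|^2e^{-2p\varphi_j}.
\]
Outside the smaller disc $|z|^{-2}\leq p$. So $\|G\|_{(m)}^2\leq Cp$.

Let $\varrho_x=\theta(|z|)\log(|z|/2)\leq0$, extended by zero to $X$. For a fixed large $p_1$, consider the singular metric
\[
\wi g=g\,\big((1+e^{2m})R_{p,m}\big)^{p_1/p}\,e^{-2\varrho_x}.
\]
Its curvature is at least $p_1c_1(L,h_0)+dd^c\varrho_x$, so Theorem \ref{T:db} applies. By \eqref{e:Rb}, $\wi g$ is uniformly comparable to $ge^{-2\varrho_x}$. The form $\db G$ is supported in $\{1\leq|z|\leq2\}$, and $|S|_g\leq1$. So there is $u$ with
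\[
\db u=\db G,\qquad\int_X|u|^2_g\,e^{-2\varrho_x}\,\omega\leq C.
\]
Then $u$ is holomorphic near $x$ and $u(x)=0$. By \eqref{e:g}, $\|u\|_{(m)}^2\leq Cp$.

The holomorphic section $G-u$ takes the value $s'(x)$ at $x$, and $\|G-u\|^2_{(m)}\leq Cp$. Thus $|s'(x)|^2\leq Cp\,\wh R_{p,m}(x)$, and \eqref{e:metric} gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:mt3}]
We use two known facts: $\phi_{p,t}\to\phi_t$ uniformly on $X$ \cite{B09,B18}, and $\phi_t\in\cC^{1,1/2}(X)$ \cite{Ch00}. Constants may now depend on $t$. Put
\[
V_m=\frac1{2p}\log R_{p,m}+\frac{tm}p\,\cdot
\]
By Lemma \ref{L:lap} and elliptic regularity, the forms $dV_m$ are bounded in $\cC^{1/2}(X)$, uniformly in $p$ and $m$. Differentiating the first formula in \eqref{e:int} gives
\begin{equation}\label{e:avg}
d\phi_{p,t}(x)=\int_\R dV_m(x)\,d\pi_x(m),\qquad
d\pi_x=\frac{2\sin\pi t}\pi\,e^{2p(V_m(x)-\phi_{p,t}(x))}\,dm\,,
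\end{equation}
where $\pi_x$ is a probability measure. By \eqref{e:Rsum}, $|\partial(2pV_m)/\partial m|\leq2$. As $\pi_x$ has mass one, it follows that $V_m\leq\phi_{p,t}+C/p$ on $X$ for all $m$.

There is a constant $M$ with $|w_i|\leq Mp$ for all $i$. By \eqref{e:Rsum}, $\pi_x$ is a convex combination of the translates by $w_i$ of one fixed probability measure. So the $\pi_x$-mass of $\{|m|>(M+1)p\}$ tends to zero, uniformly in $x$.

Fix $\varepsilon\in(0,1)$. The set of $m$ with $|m|\leq(M+1)p$ and $V_m(x)<\phi_{p,t}(x)-\varepsilon$ has $\pi_x$-mass at most $Cpe^{-2p\varepsilon}$. For the remaining $m$ with $|m|\leq(M+1)p$, and for large $p$, the function $D=\phi_t-V_m$ satisfies
\[
D\geq-\varepsilon\ \text{ on }X,\qquad D(x)\leq2\varepsilon .
\]
Since $dD$ is bounded in $\cC^{1/2}$, Taylor's formula with step $\varepsilon^{2/3}$ gives $|dD(x)|\leq C\varepsilon^{1/3}$. From \eqref{e:avg} we obtain
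\[
\limsup_{p\to\infty}\,\sup_X|d\phi_{p,t}-d\phi_t|\leq C\varepsilon^{1/3}.
\]
Letting $\varepsilon\to0$ finishes the proof.
\end{proof}

\end{document}
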